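# Convergence of the deterministic particle method for the Landau–Coulomb equation, with optimal scaling and sharp order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the deterministic particle method of Carrillo, Hu, Wang and Wu converges to the homogeneous Landau equation with Coulomb interaction. The convergence is uniform for all times and holds for large smooth data. It is achieved with $N$ particles and mollification width $\varepsilon$ whenever $N\varepsilon^3\to\infty$, and this condition is necessary. For Matérn mollifiers we obtain the sharp order $\varepsilon^4$ in relative entropy, and an $L^1$ error $N^{-a}$ with $a$ arbitrarily close to $2/3$. The proof rests on a commutator estimate for the mollified Boltzmann entropy that holds for individual atomic measures and needs no lower bound on the mollified density. The method also gives second-order convergence of the blob method for the heat, Fokker–Planck and porous medium equations in every dimension.

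## 1. Introduction

Let $V$ be an even probability density on $\mathbb R^d$ and $V_\varepsilon=\varepsilon^{-d}V(\cdot/\varepsilon)$. For particles $x_1,\dots,x_N$ with weights $\lambda_i>0$, $\sum\lambda_i=1$, put
$$\mu=\sum_i\lambda_i\delta_{x_i},\qquad g=V_\varepsilon*\mu,\qquad \psi=V_\varepsilon*\log g .$$
The function $\psi$ is the first variation of the mollified entropy $\int g\log g$. Blob methods [5, 8] use $\nabla\psi$ in place of $\nabla\log f$, and so turn a diffusion equation into a system of ODEs.

The Landau–Coulomb equation on $\mathbb R^3$ is
$$\partial_tf=\operatorname{div}(f\xi),\qquad \xi(v)=\int A(v-w)\big(\nabla\log f(v)-\nabla\log f(w)\big)f(w)\,dw, \tag{1}$$
where $A(z)=|z|^{-3}(|z|^2I-z\otimes z)$ and $A(0):=0$. The particle method of Carrillo, Hu, Wang and Wu [9], with positions now written $v_i$, is
$$\dot v_i=-\sum_j\lambda_jA(v_i-v_j)\big(\nabla\psi(v_i)-\nabla\psi(v_j)\big). \tag{2}$$
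It conserves mass, momentum and energy, and it decreases $\int g\log g$.

### Previous results

Carrillo, Esposito and Wu [8] proved convergence of the blob method for $\partial_tf=\Delta f^m$, $m>1$, with $N$ exponentially large in a power of $1/\varepsilon$. They left two problems open. One is a quantitative particle approximation with realistic $N$; computations suggest $N\sim\varepsilon^{-1.01}$ when $d=1$, $m=2$. The other is the logarithmic singularity in the heat and Landau equations. The best results we know are these.

* **Porous medium equation.** Oelschläger [19] treated $m=2$ for smooth solutions. Amassad and Zhou [2] gave a rate in $\varepsilon$ for the continuum model with $m=2$. Kim and Park [17] reach the full regime $N\varepsilon^d\to\infty$ for $m\ge2$ and random initial data. With positive viscosity they bound the expected relative energy by $C(\varepsilon+(N\varepsilon^d)^{-1/2})$.
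* **Heat equation.** Convergence of blob methods was proved in [7, 11], without a rate in $\varepsilon$ and with at least exponentially many particles. For a different, non-variational regularisation, [1] proves the rate $\varepsilon^2$ at the continuum level, and a particle rate $N^{-2/5}$ in dimension one.
* **Landau equation.** Carrillo, Delgadino and Wu [6] justify the limit $N\to\infty$ at fixed $\varepsilon$. The recent work [18] gives a conditional criterion for removing the regularisation, but does not reach atomic Coulomb dynamics or the joint limit. Convergence is known for Kac's stochastic system [13, 23], which is a different dynamics.

To our knowledge, convergence of (2) to (1) was not known under any relation between $N$ and $\varepsilon$.

### New results

We use two types of mollifier:

* **(G)** the standard Gaussian, as in [9];
* **(M$_n$)** the Matérn kernel $\widehat V(k)=(1+|k|^2)^{-n}$, with $n$ an integer and $2n>d+3$. For $d=3$, $n=4$ it is a multiple of $(3+3|x|+|x|^2)e^{-|x|}$.

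Call a probability density $f=e^\varphi$ **regular** if $\varphi$ is smooth and
$$|\varphi(0)|+|\nabla\varphi(0)|\le C_0,\qquad \varphi(x)\le C_0-|x|^2/C_0,\qquad \|\nabla^j\varphi\|_\infty\le C_j\quad(j\ge2).$$
A family is *uniformly regular* if the constants can be chosen in common. All nondegenerate Gaussians and all finite mixtures of Maxwellians are regular. No symmetry or closeness to equilibrium is involved. Write $H(g|f)=\int g\log(g/f)$.

**Theorem 1 (stability).** *Let $f_0$ be regular on $\mathbb R^3$, let $f_t$ solve (1), and let $T>0$. From distinct initial velocities, (2) has a unique global solution without collisions. There are $C,\delta_*,\theta>0$, depending only on $f_0,T,V$, with the following property. For any $N$, any weights and any distinct initial velocities such that $H_0:=H(g_0|f_0)$ satisfies $H_0+\varepsilon\le\delta_*$,*
$$\sup_{t\le T}H(g_t|f_t)\le\begin{cases}C(H_0+\varepsilon^4)&\text{in case (M}_n),\\ C(H_0+\varepsilon^2)^\theta&\text{in case (G)}.\end{cases} \tag{3}$$

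By *grid data* we mean particles at the points of $\ell\mathbb Z^d\cap B_R$, with weights proportional to the values of $f_0$.

**Theorem 2 (convergence).** *Let $f_0$ be regular on $\mathbb R^3$ and start (2) from grid data.*

**(a)** *For either type of kernel, if $\varepsilon\to0$, $\ell/\varepsilon\to0$ and $R\to\infty$, then*
$$\sup_{t\ge0}\|g_t-f_t\|_{L^1}\to0 .$$
*This can be arranged with at most $N$ particles whenever $N\varepsilon^3\to\infty$. Conversely, for any choice of positions and weights, $\varepsilon\to0$ and $\|g_0-f_0\|_{L^1}\to0$ force $N\varepsilon^3\to\infty$.*

**(b)** *In case (M$_n$) take $\ell=\varepsilon^{1+1/n}$ and $R=R_*|\log\varepsilon|^{1/2}$, with $R_*$ a large constant. For small $\varepsilon$ and all $t\le T$,*
$$c\,\varepsilon^4\le H(g_t|f_t)\le C\varepsilon^4,\qquad \|g_t-f_t\|_{L^1}\le C\varepsilon^2\le C'N^{-\frac{2n}{3n+3}}\log N .$$

For every admissible $n$, the last exponent exceeds the Monte Carlo exponent $1/2$.

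**Theorem 3 (diffusion equations, any dimension).**

**(a)** *Let $W$ have bounded derivatives of all orders $\ge2$. Let $(f_t)_{t\le T}$ be a uniformly regular solution of $\partial_tf=\Delta f+\operatorname{div}(f\nabla W)$ on $\mathbb R^d$. Then (3) holds, when $H_0+\varepsilon\le\delta_*$, for the system*
$$\dot x_i=-\nabla\psi(x_i)-\nabla W(x_i).$$
*Uniform regularity holds for every $T$ if $f_0=\gamma e^{b}$ with $\nabla b\in C_b^\infty$, where either $W=0$ and $\gamma$ is Gaussian, or $\gamma=e^{-W}$ is regular.*

**(b)** *Let $m>1$, $F(s)=s^m/(m-1)$, and let $V$ be of type (M$_n$). Let $f$ solve $\partial_tf=\Delta f^m$ on $\mathbb T^d$, with a smooth positive probability density as initial datum. Let $\dot x_i=-\nabla V_\varepsilon*F'(g)(x_i)$ and $\varepsilon\le1$. Then*
$$E(t):=\int \big[F(g_t)-F(f_t)-F'(f_t)(g_t-f_t)\big]\le C_T\big(E(0)+\varepsilon^4\big),\qquad t\le T.$$
*For a full periodic grid with $N\ge\varepsilon^{-d(1+1/n)}$ points, weighted by $f_0$, one has $E(0)\le C\varepsilon^4$.*

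With $d=1$ and $n=100$, part (b) gives the scaling $N\sim\varepsilon^{-1.01}$ mentioned in [8].

**Scope.** Time is continuous, and the convolution defining $\psi$ is evaluated exactly. The Gaussian exponent $\theta=e^{-CT}$ is not claimed to be optimal. Theorem 3(b) does not cover free boundaries, for which [17] proves qualitative convergence from random data.

**Method and credit.** Comparing $g$ with a smooth solution through a modulated energy goes back to Oelschläger [19], as does the use of kernels with algebraic Fourier decay; see also [17, 21]. Tabary [22] used relative entropy to compare two solutions of (1). Our coercivity step adapts Desvillettes' argument [12] to atomic measures. The main new ingredient is Proposition 4, which bounds the commutator by the relative entropy itself. It uses neither the entropy of $\mu$, which is infinite, nor the entropy of an $N$-particle law.

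## 2. Preliminaries

Write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\|\cdot\|=\|\cdot\|_{L^2}$. Constants in $\lesssim$ never depend on $\varepsilon\in(0,1]$ or on $\mu$.

**The Matérn kernel.** It equals $c\,r^\nu K_\nu(r)$, where $r=|x|$ and $\nu=n-d/2>3/2$. We use the following facts:
$$0<V\in C^3,\qquad |\nabla V|\le V,\qquad |\nabla^jV|\lesssim V\ \ (j\le3),\qquad \int e^{3|y|/4}|\nabla^jV|\,dy<\infty\ \ (j\le 2n-1). \tag{4}$$
The gradient bound follows from $(r^\nu K_\nu)'=-r^\nu K_{\nu-1}$ and $K_{\nu-1}\le K_\nu$. The rest follows from the standard expansions of $K_\nu$. At infinity, $V\asymp r^{\nu-1/2}e^{-r}$ and all its derivatives are $O(V)$. At zero, the leading nonsmooth term is $r^{2n-d}$, multiplied by $\log r$ if $d$ is even.

**Entropy bounds.** Let $f=e^\varphi$ be regular, let $\mu$ be a compactly supported probability measure, and let $g=V_\varepsilon*\mu$. Set
$$H=H(g|f),\qquad s=\sqrt g,\qquad \sigma=\sqrt f,\qquad u=s-\sigma,\qquad h=\|u\|.$$
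Then $\sigma$ is a Schwartz function and $h^2\le H$. The weighted Pinsker inequality [3] states that, for any $p\ge0$,
$$\int p\,|g-f|\le\Big(\tfrac32+\log\int e^{2p}f\Big)\big(\sqrt H+H/2\big).$$
Take $p=c\langle x\rangle^2$ with $c$ small, and use $u^2\le|g-f|$. For $H\le1$ this gives
$$\|\langle x\rangle u\|^2\le\int\langle x\rangle^2|g-f|\lesssim H^{1/2},\qquad \int\langle x\rangle^2d\mu\le\int\langle x\rangle^2g\lesssim1. \tag{5}$$

**The commutator.** Put $\eta=V_\varepsilon*\nabla\log(g/f)=\nabla\psi-V_\varepsilon*\nabla\varphi$. For a vector field $\xi$ define
$$\mathcal C[\xi]=\int\xi\cdot\eta\,d\mu-\int g\,\xi\cdot\nabla\log\frac gf=\int z\cdot\nabla\log\frac gf,\qquad z=V_\varepsilon*(\xi\mu)-\xi g. \tag{6}$$

Suppose $\partial_tf=\operatorname{div}(f\xi)$ with $\nabla\xi$ bounded, and $\dot x_i=-U(x_i)$. Then
$$\int\partial_tg\,\log\frac gf=-\int\eta\cdot U\,d\mu .$$
Also $\partial_t\varphi=\operatorname{div}\xi+\xi\cdot\nabla\varphi$, so $-\int g\,\partial_t\varphi=\int g\,\xi\cdot\nabla\log(g/f)$. Hence
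$$\frac{dH}{dt}=-\int\eta\cdot(U-\xi)\,d\mu-\mathcal C[\xi]. \tag{7}$$
These operations are justified because $g$ and $\nabla g$ decay exponentially, while the other factors grow at most polynomially.

## 3. The commutator estimate

For $H\le1$ define
$$\Omega=H+\varepsilon^4\ \text{ in case (M}_n),\qquad \Omega=(H+\varepsilon^2)\log\frac{e^2}{H+\varepsilon^2}\ \text{ in case (G)}.$$
In both cases $H+\varepsilon^4\le\Omega\lesssim1$.

**Proposition 4.** *If $f$ is regular, $\nabla\xi\in C_b^\infty$ and $H\le1$, then $|\mathcal C[\xi]|\le C\Omega$. The constant depends only on $V$, the regularity constants of $f$, and the bounds on finitely many derivatives of $\xi$ of order $\ge1$.*

### 3.1. The Gaussian kernel

Let $I(g)=\int|\nabla g|^2/g$. We need a reverse logarithmic Sobolev inequality. Related bounds between scores and Hellinger distances of Gaussian mixtures appear in empirical Bayes theory [10, 16]. Here the bound must be uniform in $\mu$ and lose only one logarithm.

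**Lemma 5.** *In case (G), for all $L\ge1$,*
$$\varepsilon^2I(g)\le C_d\big(L^2h^2+\varepsilon^2I(f)+e^{-L^2/8}\big).$$

*Proof.* By scaling we may take $\varepsilon=1$. Let $X\sim\mu$ and let $Z$ be an independent standard Gaussian. Then $\nabla\log g(x)=-\mathbb E[Z\mid X+Z=x]$. Jensen's inequality gives $\int g\,e^{|\nabla\log g|^2/4}\le2^{d/2}$. So the set $\{|\nabla\log g|>L\}$ contributes $O(e^{-L^2/8})$ to $I(g)$. It remains to bound
$$J=\int g|a|^2=\int a\cdot\nabla g,\qquad a=\mathbf 1_{\{|\nabla\log g|\le L\}}\nabla\log g .$$

Choose a real Schwartz function $\chi$ with $\widehat\chi=1$ on $B_1$, and put $\chi_L=L^d\chi(L\,\cdot)$. The Fourier transform of $\nabla V-\nabla\chi_L*V$ is $ik\,e^{-|k|^2/2}(1-\widehat\chi(k/L))$, whose $H^d$ norm is $O(e^{-L^2/4})$. Therefore
$$\|\nabla g-\nabla\chi_L*g\|_{L^1}\le\|\nabla V-\nabla\chi_L*V\|_{L^1}\lesssim e^{-L^2/4}.$$

Put $D_y=s(\cdot-y)-s$, so that $\|D_y\|\le2h+|y|\,\|\nabla\sigma\|$. Since $\int\nabla\chi_L=0$,
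$$\nabla\chi_L*g=\int\nabla\chi_L(y)\,(2sD_y+D_y^2)\,dy .$$
We have $\|sa\|=\sqrt J$, $|a|\le L$ and $\int|y|^j|\nabla\chi_L|\lesssim L^{1-j}$. With $M=Lh+\|\nabla\sigma\|$, it follows that
$$J\lesssim\sqrt J\,M+M^2+Le^{-L^2/4}.$$
Absorb the first term and use $I(f)=4\|\nabla\sigma\|^2$. ∎

*Proof of Proposition 4 in case (G).* We have $\int V_\varepsilon(x-y)(y-x)\,d\mu(y)=\varepsilon^2\nabla g(x)$. Taylor's formula therefore gives
$$z=\varepsilon^2(D\xi)\nabla g+z',\qquad |z'|\lesssim\int V_\varepsilon(x-y)|x-y|^2\,d\mu(y).$$
By Cauchy–Schwarz, $|z'|^2/g\lesssim\int V_\varepsilon(x-y)|x-y|^4d\mu(y)$. Thus $\int|z|^2/g\lesssim\varepsilon^4(I(g)+1)$. By (5), $\int g|\nabla\log(g/f)|^2\lesssim I(g)+1$. So (6) gives
$$|\mathcal C[\xi]|\lesssim\varepsilon^2I(g)+\varepsilon^2.$$
Apply Lemma 5 with $L^2=8\log\big(e^2/(H+\varepsilon^2)\big)$. ∎

### 3.2. The Matérn kernels

**Step 1: $z$ is an operator of order $-1$ applied to $g$.** Let $P(\zeta)=(1-\zeta\cdot\zeta)^n$, so that $\mu=P(\varepsilon\partial)g$. The transpose of Leibniz's formula reads
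$$\xi\,P(\varepsilon\partial)g=\sum_\alpha\frac{(-\varepsilon)^{|\alpha|}}{\alpha!}P^{(\alpha)}(\varepsilon\partial)\big(g\,\partial^\alpha\xi\big).$$
Convolve with $V_\varepsilon$. The term $\alpha=0$ gives $\xi g$. Hence $z=Sg$, where
$$SG(x)=\int k(x,y)G(x-\varepsilon y)\,dy,\qquad k(x,y)=\sum_{1\le|\alpha|\le2n}\varepsilon^{|\alpha|}\kappa_\alpha(y)\,\partial^\alpha\xi(x-\varepsilon y), \tag{8}$$
and $\kappa_\alpha=\frac{(-1)^{|\alpha|}}{\alpha!}P^{(\alpha)}(\partial)V$.

Only derivatives of $V$ of order at most $2n-1$ occur. By (4), $\kappa=\sum|\kappa_\alpha|$ satisfies $\int\kappa\, e^{3|y|/4}<\infty$. Moreover,
$$|k|+|\nabla_xk|\lesssim\varepsilon\kappa(y),\qquad \|SG\|\lesssim\varepsilon\|G\|,\qquad\|\nabla SG\|\lesssim\|G\|. \tag{9}$$
The last bound follows from Plancherel's theorem, since $\widehat{\kappa_\alpha}$ is a smooth rational function of degree at most $-1$.

For $|\alpha|=1$ the kernel $\kappa_\alpha$ is odd, so it gains a further factor $\varepsilon$ on smooth functions. The terms with $|\alpha|\ge2$ already carry $\varepsilon^2$. Thus
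$$\|S1\|_{W^{1,\infty}}+\|\langle x\rangle S\sigma\|+\|\nabla S\sigma\|\lesssim\varepsilon^2. \tag{10}$$

**Step 2: the logarithmic gradient.** Put $\rho=\varepsilon\nabla s/s$. By (4), $|\rho|\le\frac12$ and $\varepsilon^3|\nabla^3s|\lesssim s$. Interpolation gives
$$\varepsilon\|\nabla u\|\lesssim h^{2/3}\big(\varepsilon^3\|\nabla^3u\|\big)^{1/3}\lesssim h^{2/3}. \tag{11}$$
Let $\beta=\sigma\rho-\varepsilon\nabla\sigma=\varepsilon\nabla u-u\rho$. The first expression gives $\|\langle x\rangle^4\beta\|\lesssim1$, and the second gives $\|\beta\|\lesssim h^{2/3}$. By Hölder's inequality, $\|\langle x\rangle\beta\|\lesssim h^{1/2}$. Since $|\nabla\sigma|\lesssim\langle x\rangle\sigma$, we obtain
$$\big\||\rho|\,|\nabla\sigma|\big\|\lesssim\varepsilon+h^{1/2}. \tag{12}$$

**Step 3: expansion in $\sqrt g$.** Now put $D_y=s(\cdot-\varepsilon y)-s$. The identity
$$s(x-\varepsilon y)^2=2s(x)s(x-\varepsilon y)-s(x)^2+D_y(x)^2$$
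gives $Y:=z/s=Y_1+Y_2+Y_3$, where
$$Y_1=2S\sigma-\sigma S1,\qquad Y_2=2Su-uS1,\qquad Y_3=\frac1s\int k(\cdot,y)D_y^2\,dy .$$
By (9)–(11),
$$\|\langle x\rangle Y_1\|+\|\nabla Y_1\|\lesssim\varepsilon^2,\qquad \varepsilon^{-1}\|Y_2\|+\|\nabla Y_2\|\lesssim h+\varepsilon h^{2/3}\lesssim h+\varepsilon^2 .$$

To treat $Y_3$, set
$$\rho_y^*(x)=|\rho(x)|+|\rho(x-\varepsilon y)|+\int_0^1|\rho(x-t\varepsilon y)|\,dt .$$
Since $|\rho|\le\frac12$, we have $s(x-t\varepsilon y)\le e^{|y|/2}s(x)$ for $t\in[0,1]$. Consequently
$$|D_y|\le e^{|y|/2}s,\qquad |D_y|+\varepsilon|\nabla D_y|\lesssim\langle y\rangle e^{|y|/2}s\,\rho_y^* .$$
Differentiating,
$$\nabla Y_3=\frac1s\int\Big[\nabla_xk\,D_y^2+\frac k\varepsilon\otimes\big(2D_y\,\varepsilon\nabla D_y-D_y^2\rho\big)\Big]dy .$$
Together with (9), this yields
$$\varepsilon^{-1}|Y_3|+|\nabla Y_3|\lesssim\int\kappa(y)\langle y\rangle e^{|y|/2}\,|D_y|\,\rho_y^*\,dy .$$

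For every $t\in[0,1]$, Taylor's formula for $\sigma$ gives
$$\|D_y+\varepsilon y\cdot\nabla\sigma(\cdot-t\varepsilon y)\|\le2h+C\varepsilon^2|y|^2.$$
Use this for each translate of $\rho$ in $\rho_y^*$, with the matching value of $t$. By (12) and $|\rho|\le\frac12$,
$$\|D_y\,\rho_y^*\|\lesssim h+\varepsilon^2|y|^2+\varepsilon|y|(\varepsilon+h^{1/2})\lesssim\langle y\rangle^2(h+\varepsilon^2).$$
The weight $\kappa\langle y\rangle^3e^{|y|/2}$ is integrable. Therefore $\varepsilon^{-1}\|Y_3\|+\|\nabla Y_3\|\lesssim h+\varepsilon^2$.

**Step 4: conclusion.** Since $2\nabla\sigma=\sigma\nabla\varphi$, we have $s\nabla\log(g/f)=2\nabla u-u\nabla\varphi$. Integrating by parts in (6),
$$\mathcal C[\xi]=-\int u\,(2\operatorname{div}Y+\nabla\varphi\cdot Y).$$
Step 3, (5) and Young's inequality give
$$\begin{aligned}|\mathcal C[\xi]|&\lesssim h\|\nabla Y\|+h\|\langle x\rangle Y_1\|+\|\langle x\rangle u\|\,\|Y_2+Y_3\|\\&\lesssim\big(H^{1/2}+\varepsilon H^{1/4}\big)\big(H^{1/2}+\varepsilon^2\big)\lesssim H+\varepsilon^4 .\end{aligned}$$
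This completes the proof of Proposition 4. ∎

## 4. The Landau flow preserves regularity

We use two known results.

**(K1)** If $f_0\ge0$ is smooth and each of its derivatives, including $f_0$ itself, is $O(e^{-c|v|^2})$, then (1) has a unique global classical solution. This solution is bounded in the Schwartz class on every interval $[0,T]$. See Guillen–Silvestre [14, Theorem 1.2 and §2], together with the local theory in [15, Theorem 1.1] near $t=0$.

**(K2)** Let $a,B,c$ be continuous on $[0,T]\times\mathbb R^d$ and bounded together with all their spatial derivatives, with $a$ symmetric and nonnegative. Then
$$\partial_tr=a:\nabla^2r+B\cdot\nabla r+cr,\qquad r(0)=1,$$
has a classical solution that is bounded together with all its spatial derivatives. Bounded classical solutions of such equations obey the comparison principle. This is Oleĭnik's theorem, and it requires no ellipticity; see [20, §§3.1–3.2].

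**Lemma 6.** *If $f_0$ is regular, then $(f_t)_{t\le T}$ is uniformly regular, and the field $\xi$ in (1) is bounded in $C_b^\infty$ on $[0,T]$.*

*Proof.* With $\bar a=A*f$, equation (1) reads $\partial_tf=\bar a:\nabla^2f+8\pi f^2$. We have $|A(z)|\lesssim|z|^{-1}$ and $|\nabla A(z)|\lesssim|z|^{-2}$. So (K1) gives
$$|\bar a|\lesssim\langle v\rangle^{-1},\qquad|\nabla^j\bar a|\lesssim\langle v\rangle^{-2}\quad(j\ge1).$$
Hence both $\bar a\nabla\varphi_0$ and $\nabla(\bar a\nabla\varphi_0\cdot\nabla\varphi_0)$ are bounded in $C_b^\infty$. Define
$$\Phi_t=\varphi_0+\int_0^t\bar a_\tau\nabla\varphi_0\cdot\nabla\varphi_0\,d\tau,\qquad p=\nabla(\Phi-\varphi_0).$$
Then $p$ is bounded in $C_b^\infty$ and $|\Phi-\varphi_0|\lesssim\langle v\rangle$. Apply (K2) with
$$a=\bar a,\qquad B=2\bar a\nabla\Phi,\qquad c=\bar a:\nabla^2\Phi+2\bar a\nabla\varphi_0\cdot p+\bar ap\cdot p+8\pi f .$$
By comparison, $e^{-Ct}\le r\le e^{Ct}$, so $\log r$ is bounded in $C_b^\infty$.

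A direct computation shows that $G=e^\Phi r$ is a bounded solution of the linear equation $\partial_tG=\bar a:\nabla^2G+8\pi fG$ with $G(0)=f_0$. So $G=f$, and $\varphi=\Phi+\log r$ has the required bounds. Finally, $\xi=\bar a\nabla\varphi-A*\nabla f$ is bounded in $C_b^\infty$. ∎

## 5. Proof of Theorem 1

### 5.1. The particle system is globally well posed

The field $\nabla\psi(v)$ is $C^1$ jointly in $v$ and the particle positions. So (2) is locally well posed away from collisions. Energy conservation keeps the positions bounded. Since $|A(z)|\lesssim|z|^{-1}$, the right side of (2) is bounded too. The constants in this subsection may depend on $\varepsilon$ and on the data.

Suppose the maximal existence time $t_*$ is finite. Then every $v_i$ has a limit at $t_*$, and at least two of the limits equal some $v_*$. Let $\mathcal J$ be the set of all indices with limit $v_*$, and put
$$X=\sum_{i,j\in\mathcal J}\lambda_i\lambda_j|v_i-v_j|^2.$$
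Interactions inside $\mathcal J$ conserve its momentum and energy, so they do not change $X$. For $t$ near $t_*$, the field generated by the remaining terms of (2) is uniformly Lipschitz near $v_*$. Hence $X'\ge-CX$, which contradicts $X\to0$.

### 5.2. The entropy balance

By Lemma 6, the results of Sections 2 and 3 apply uniformly on $[0,T]$. We work at a time when $H+\varepsilon\le\delta_0$, where $\delta_0\le1$ is fixed in §5.4. Define
$$K_\varepsilon(v,w)=A(v-w)\big(V_\varepsilon*\nabla\varphi(v)-V_\varepsilon*\nabla\varphi(w)\big),$$
and define $K_0$ in the same way without the convolution. Put
$$\zeta(v)=\int K_\varepsilon(v,w)\,d\mu(w)-\int K_0(v,w)f(w)\,dw,$$
$$q(v,w)=(v-w)\times\big(\eta(v)-\eta(w)\big),\qquad Q(v)=\int_{w\ne v}\frac{|q(v,w)|^2}{|v-w|^3}\,d\mu(w).$$
For the system (2),
$$U(v)-\xi(v)=\int A(v-w)\big(\eta(v)-\eta(w)\big)\,d\mu(w)+\zeta(v).$$
Symmetrise in $(v,w)$ and use $A(z)p\cdot p=|z\times p|^2/|z|^3$. Then (7) becomes
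$$\frac{dH}{dt}=-\frac12\int Q\,d\mu-\int\eta\cdot\zeta\,d\mu-\mathcal C[\xi]. \tag{13}$$

### 5.3. The Coulomb singularity

We claim that, for every $v$,
$$|\zeta(v)|+|v\cdot\zeta(v)|\lesssim H^{1/2}+\varepsilon^2\lesssim\Omega^{1/2}. \tag{14}$$

Since $A(z)z=0$, we have $v\cdot K_\varepsilon(v,w)=w\cdot K_\varepsilon(v,w)$, and likewise for $K_0$. Also $\|\nabla^2(V_\varepsilon*\varphi-\varphi)\|_\infty\lesssim\varepsilon^2$, so $|K_\varepsilon-K_0|\lesssim\varepsilon^2$. It therefore suffices to bound $\int G\,d(\mu-f)$, where $G(w)$ is either $w\cdot K_\varepsilon(v,w)$ or a component of $K_\varepsilon(v,w)$. With $r=|v-w|$, these functions satisfy, uniformly in $v$,
$$|G(w)|\lesssim\langle w\rangle,\qquad|\nabla^2G(w)|\lesssim\langle w\rangle(1+r^{-2})\quad(w\neq v).$$

Put $\omega(w)=\langle w\rangle\,\varepsilon^2/(\varepsilon+r)^2$. Then
$$|G(w+\varepsilon y)+G(w-\varepsilon y)-2G(w)|\lesssim\langle y\rangle^3\big(\varepsilon^2\langle w\rangle+\omega(w)\big).$$
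Indeed, if $r\ge2\varepsilon\langle y\rangle$ this follows from the bound on $\nabla^2G$. Otherwise it follows from the bound on $G$, because $\varepsilon+r\le3\varepsilon\langle y\rangle$. Integrate against $V(y)\,dy\,d\mu(w)$. As $V$ is even, we obtain
$$\Big|\int G\,d(\mu-g)\Big|\lesssim\varepsilon^2+\int\omega\,d\mu .$$

For $|y|\le1$ we have $\omega(w+\varepsilon y)\ge\omega(w)/8$, so $\omega\lesssim V_\varepsilon*\omega$. Therefore, by (5),
$$\int\omega\,d\mu\lesssim\int\omega g\le\int\langle w\rangle|g-f|+\varepsilon^2\int\frac{\langle w\rangle f(w)}{|v-w|^2}\,dw\lesssim H^{1/2}+\varepsilon^2 .$$
Finally, $|\int G\,(g-f)|\lesssim H^{1/2}$ by (5). This proves (14).

### 5.4. Coercivity for atomic measures

Let $\tau$ range over a bounded set of $C_c^\infty$ vector fields. Since $\int f(\operatorname{div}\tau+\tau\cdot\nabla\varphi)=0$, formula (6) and Proposition 4 give
$$\Big|\int\tau\cdot\eta\,d\mu\Big|=\Big|\mathcal C[\tau]-\int(g-f)(\operatorname{div}\tau+\tau\cdot\nabla\varphi)\Big|\lesssim\Omega^{1/2}. \tag{15}$$

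Fix a nonzero $\chi\in C_c^\infty(B_1)$ with $\chi\ge0$. Let $(p_0,p_1,p_2,p_3)=(1,w_1,w_2,w_3)$. The Gram matrix $\int p_jp_k\chi f$ is uniformly positive definite, because $f\ge c$ on $B_1$. It differs from $\int p_jp_k\chi\,d\mu$ by $O(H^{1/2}+\varepsilon^2)$.

So, if $\delta_0$ is small, there are functions $\vartheta_0,\dots,\vartheta_3$ with $\int p_j\vartheta_k\,d\mu=\delta_{jk}$, each equal to $\chi$ times an affine function with bounded coefficients. For these functions,
$$\int q(v,w)\vartheta_k(w)\,d\mu(w)+\int(v-w)\times\eta(w)\,\vartheta_k(w)\,d\mu(w)=\begin{cases}v\times\eta(v),&k=0,\\-e_k\times\eta(v),&k=1,2,3.\end{cases}$$
By Cauchy–Schwarz, the first integral is $O(\langle v\rangle^{3/2}Q(v)^{1/2})$. By (15), the second is $O(\langle v\rangle\Omega^{1/2})$. Hence
$$|\eta(v)|+|v\times\eta(v)|\lesssim\langle v\rangle^{3/2}Q(v)^{1/2}+\langle v\rangle\Omega^{1/2}. \tag{16}$$

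### 5.5. Conclusion

We use the identity
$$\langle v\rangle^2\,\eta\cdot\zeta=\eta\cdot\zeta+(v\cdot\eta)(v\cdot\zeta)+(v\times\eta)\cdot(v\times\zeta).$$
With (14) and (16), it gives
$$|\eta\cdot\zeta|\le C\big(\langle v\rangle^{1/2}Q^{1/2}+\Omega^{1/2}\big)\Omega^{1/2}\le\tfrac14Q+C'\langle v\rangle\Omega .$$
Insert this in (13), and use (5) and Proposition 4. We find
$$\frac{dH}{dt}\le C\Omega\qquad\text{whenever }H+\varepsilon\le\delta_0. \tag{17}$$

In case (M$_n$), this gives $H(t)+\varepsilon^4\le e^{Ct}(H_0+\varepsilon^4)$.

In case (G), $\delta=H+\varepsilon^2$ satisfies $\delta'\le C\delta\log(e^2/\delta)$. Hence $\log(e^2/\delta(t))\ge e^{-Ct}\log(e^2/\delta(0))$, and so $\delta(t)\le e^2\delta(0)^\theta$ with $\theta=e^{-CT}$.

If $\delta_*$ is small, these bounds keep $H+\varepsilon<\delta_0$. By continuity they hold on all of $[0,T]$. ∎

## 6. Grid data and proof of Theorem 2

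**Lemma 7.** *Let $f$ be regular on $\mathbb R^d$, let $2n>d+3$, and let $V$ be of type (G) or (M$_n$). For $\varepsilon$ small, $\ell\le\varepsilon$ and $R$ large, the grid data for $f$ satisfy*
$$H(g|f)\lesssim\varepsilon^4+(\ell/\varepsilon)^{4n}+e^{-cR^2}.$$

*Proof.* Let
$$\bar g(x)=\sum_{y\in\ell\mathbb Z^d}\ell^df(y)V_\varepsilon(x-y),\qquad B=\{|x|\le\varepsilon^{-1/2}\}.$$
For $x\in B$ and all $y$ we have $\varphi(x-\varepsilon y)-\varphi(x)\le C\sqrt\varepsilon\,|y|$. For $|y|\le\varepsilon^{-3/2}$ this follows from $|\nabla\varphi|\lesssim\langle\cdot\rangle$. For larger $|y|$ it follows from $\varphi\le C$ and $\varphi(x)\ge-C/\varepsilon$. Thus, for small $\varepsilon$,
$$|\nabla^jf(x-\varepsilon y)|\lesssim\langle x\rangle^jf(x)\,e^{|y|/2}\qquad(x\in B). \tag{18}$$
In particular, $|V_\varepsilon*f-f|\lesssim\varepsilon^2\langle x\rangle^2f$ on $B$.

Put $G_x(y)=V(y)f(x-\varepsilon y)$. For $x\in B$, the distribution $(1-\Delta)^nG_x$ is a measure of total variation $O(f(x))$. In case (M$_n$) this follows from (18), (4) and $(1-\Delta)^nV=\delta$. In case (G) it follows from (18) directly. So $|\widehat{G_x}(k)|\lesssim f(x)\langle k\rangle^{-2n}$, and Poisson summation gives
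$$|\bar g-V_\varepsilon*f|(x)\le\sum_{j\in\mathbb Z^d\setminus\{0\}}\big|\widehat{G_x}(2\pi\varepsilon j/\ell)\big|\lesssim(\ell/\varepsilon)^{2n}f(x)\qquad(x\in B).$$
It follows that $\bar g\lesssim f$ on $B$.

Now $g=(\bar g-g^{\rm out})/Z$, where $g^{\rm out}$ is the contribution of the lattice points outside $B_R$, and $Z$ normalises the mass. We have $0\le g^{\rm out}\le\bar g$ and $\int g^{\rm out}\lesssim e^{-cR^2}$. Hence $\int_B(g^{\rm out})^2/f\lesssim e^{-cR^2}$. Poisson summation for the Schwartz function $f$ gives $|Z-1|\lesssim\ell^4+e^{-cR^2}$. Therefore
$$\int_B\Big(g\log\frac gf-g+f\Big)\le\int_B\frac{(g-f)^2}f\lesssim\varepsilon^4+(\ell/\varepsilon)^{4n}+e^{-cR^2}.$$

Outside $B$ we use $g\lesssim1$, which holds because $\ell\le\varepsilon$. The integrand is then at most $C\langle x\rangle^2(g+f)$. Its integral over $B^c$ is at most $C\varepsilon^4\int\langle x\rangle^{10}(g+f)\lesssim\varepsilon^4$. ∎

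*Proof of Theorem 2(a).* Lemma 7 and Theorem 1 give $\sup_{t\le T}H(g_t|f_t)\to0$ for each $T$.

Let $\mathcal M$ be the Maxwellian with the mass, momentum and energy of $f_0$. Since $f_0$ has finite entropy and moments of all orders, $H(f_t|\mathcal M)$ decreases to $0$ as $t\to\infty$, by [4]. The function $H(g_t|\mathcal M)$ is also nonincreasing, by the conservation laws and entropy dissipation of (2). By (5), for fixed $T$,
$$H(g_T|\mathcal M)-H(f_T|\mathcal M)=H(g_T|f_T)+\int(g_T-f_T)\log\frac{f_T}{\mathcal M}\longrightarrow0 .$$
Pinsker's inequality now gives
$$\limsup\ \sup_{t\ge0}\|g_t-f_t\|_{L^1}\le2\sqrt{2H(f_T|\mathcal M)}.$$
Let $T\to\infty$.

Suppose $\Lambda=(N\varepsilon^3)^{1/6}\to\infty$. Take $\ell=\varepsilon/\Lambda$ and $R=\Lambda/3$. The grid then has at most $(3R/\ell)^3=N$ points.

Conversely, suppose $V_\varepsilon*\mu\to f_0$ in $L^1$ as $\varepsilon\to0$. Let $\chi$ be the uniform probability density on $B_a$. Since $\widehat V$ has no zeros, Wiener's Tauberian theorem gives, for each $\tau>0$, a function $p\in L^1$ with $\|\chi-p*V\|_{L^1}\le\tau$. Then $|\int p-1|\le\tau$, and $p_\varepsilon*V_\varepsilon*\mu\to(\int p)f_0$ in $L^1$. As $\tau$ is arbitrary, $\chi_\varepsilon*\mu\to f_0$ in $L^1$.

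The support of $\chi_\varepsilon*\mu$ has volume at most $N\varepsilon^3|B_a|$. If $N\varepsilon^3$ stayed bounded along a subsequence, then for small $a$ this support would carry less than half the mass of $f_0$. This is a contradiction. ∎

*Proof of Theorem 2(b).* Choose $R_*$ so that $e^{-cR^2}\le\varepsilon^4$. The upper bounds follow from Lemma 7, Theorem 1, Pinsker's inequality and
$$N\asymp\varepsilon^{-3(1+1/n)}|\log\varepsilon|^{3/2}.$$
For the lower bound, Poisson summation gives $\int|v|^2d\mu_0=\int|v|^2f_0+O(\varepsilon^4)$. Both evolutions conserve energy, so
$$\int|v|^2(g_t-f_t)=\varepsilon^2\int|y|^2V+O(\varepsilon^4).$$
By (5), $H(g_t|f_t)^{1/2}\gtrsim\varepsilon^2$. ∎

## 7. Proof of Theorem 3

**(a)** The particle velocities are $C^1$ in the positions and grow at most linearly, so the solution is global. Take $\xi=\nabla\varphi+\nabla W$. Then $U-\xi=\eta+\zeta$, where $\zeta=V_\varepsilon*\nabla\varphi-\nabla\varphi$ is uniformly $O(\varepsilon^2)$. By (7) and Proposition 4, as long as $H\le1$,
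$$\frac{dH}{dt}=-\int(|\eta|^2+\eta\cdot\zeta)\,d\mu-\mathcal C[\xi]\le C\Omega .$$
This is (17), and we conclude as in §5.5.

In both stated examples, $f_t=\gamma_tr_t$ with $r_t(x)=\mathbb E\,e^{b(X_t^x)}$.

* If $W=0$, then $\gamma_t=e^{t\Delta}\gamma$. By Gaussian conditioning, $X_t^x$ is an affine function of $x$ plus a Gaussian vector independent of $x$.
* If $\gamma=e^{-W}$, then $\gamma_t=\gamma$, and $X_t^x$ solves $dX=-\nabla W(X)\,dt+\sqrt2\,dB$ with $X_0=x$.

In either case, all $x$-derivatives of $X_t^x$ of order $\ge1$ are bounded by deterministic constants on $[0,T]$. Hence $|\nabla^jr_t|\lesssim r_t$ for all $j$. Also $r_t(0)\asymp1$. So $f_t$ is uniformly regular.

**(b)** By the maximum principle and classical parabolic theory, $f$ is smooth and bounded away from zero. Since $g$ is bounded below for fixed $\varepsilon$, the particle system is globally well posed. Put
$$u=g-f,\quad p=F'(g)-F'(f),\quad \xi=\nabla F'(f),\quad \eta=V_\varepsilon*\nabla p,\quad\zeta=V_\varepsilon*\xi-\xi=O(\varepsilon^2).$$
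Formula (8) holds for periodic functions, so $\int\eta\cdot\xi\,d\mu=\int\nabla p\cdot(g\xi+Sg)$. Differentiating $E$,
$$E'=-\int(|\eta|^2+\eta\cdot\zeta)\,d\mu+\int p\operatorname{div}Sg-\int g\,\xi\cdot\nabla p-\int F''(f)\operatorname{div}(f\xi)\,u .$$
The first term is at most $C\varepsilon^4$. Integrate by parts and use $\int f|\xi|^2=-\int f^m\operatorname{div}\xi$. The last two terms then sum to
$$\int\big(g^m-f^m-mf^{m-1}u\big)\operatorname{div}\xi\lesssim E .$$

It remains to bound $\int p\operatorname{div}Sg$. The symbols $k\,\widehat{\kappa_\alpha}(k)$ are smooth rational functions of degree at most $0$. By the Mikhlin multiplier theorem and transference, $\operatorname{div}S$ is bounded on $L^r(\mathbb T^d)$ for $1<r<\infty$, uniformly in $\varepsilon$. As in (10), $|\operatorname{div}Sf|\lesssim\varepsilon^2$.

Split $u=u_1+u_2$ and $p=p_1+p_2$ according to whether $|u|\le1$ or $|u|>1$. Since $f$ takes values in a compact subset of $(0,\infty)$,
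$$\int\big(u_1^2+|u_2|^m\big)\lesssim E,\qquad|p_1|\lesssim|u_1|,\qquad|p_2|\lesssim|u_2|^{m-1}.$$
Thus $|\int p\operatorname{div}Sf|\lesssim\varepsilon^2(E^{1/2}+E)$.

Each of the four terms $\int p_i\operatorname{div}Su_j$ is $O(E)$. To see this, apply Young's inequality in $L^{r'}\times L^r$ with $r$ as follows.

| $(i,j)$ | $(1,1)$ | $(1,2)$ | $(2,1)$ | $(2,2)$ |
|---|---|---|---|---|
| $r$ | $2$ | $\min(2,m)$ | $\max(2,m)$ | $m$ |

In each case $\int(|p_i|^{r'}+|u_j|^r)\lesssim E$. Hence $E'\le C(E+\varepsilon^4)$, and Gronwall's lemma gives the claim.

For a periodic grid of spacing $\ell=N^{-1/d}\le\varepsilon^{1+1/n}$, the Poisson summation argument of Lemma 7 gives
$$\|g_0-f_0\|_\infty\lesssim\varepsilon^2+(\ell/\varepsilon)^{2n}\lesssim\varepsilon^2.$$
So $E(0)\lesssim\varepsilon^4$. ∎
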